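\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\IK}{\operatorname{I}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\BDiff}{\operatorname{BDiff}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\hofib}{\operatorname{hofib}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator*{\tfib}{tfib}

\theoremstyle{plain}
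\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Graph homology and diffeomorphisms of the $4$-disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich's configuration space integrals attach a characteristic class of framed smooth $D^4$-bundles to each cohomology class of the even graph complex. Watanabe showed that the classes of trivalent graphs are non-zero. We prove the same for all the other classes, so that the real homotopy of $\BDiff_\partial(D^4)$ maps onto the whole of graph homology. It follows that $\pi_i\Diff(S^4)\otimes\Q$ is non-zero for every odd $i\geq9$ and that its rank grows at least exponentially with $i$.
\end{abstract}

\maketitle
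\tableofcontents

\section{Introduction}

In this paper we prove that Kontsevich's characteristic classes of smooth bundles of $4$-disks are all non-trivial. These classes \cite{Kon} are indexed by the cohomology of a complex of graphs. They are given by the same configuration space integrals that establish the formality of the little disks operad \cite{LV}. Watanabe \cite{Wat} showed that the classes of trivalent graphs do not vanish, and so disproved the four-dimensional Smale conjecture. Trivalent graphs occupy a single degree in each loop order, and we are concerned with all the other degrees.

To state the result, let $\cG$ be the real vector space spanned by connected graphs without loops whose vertices have valence at least $3$. The edges are ordered, and a permutation of the edges acts by its sign. A graph with $e$ edges and $v$ vertices has \emph{degree} $3e-4v$ and \emph{loop order} $\ell=e-v+1$. The differential is the alternating sum of the contractions of edges. We write $\cH_n$ for the dual of $H^n(\cG)$ and call it \emph{graph homology}. In loop order $\ell$ the lowest degree is $\ell-1$, and it is the degree of the trivalent graphs.

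A framed smooth $D^4$-bundle over $X$, trivialized along the boundary, determines a linear map $H^*(\cG)\to H^*(X;\R)$, which we recall in Section~\ref{sec:stokes}. The homotopy groups of $\Omega^4SO(4)$ are finite, so framings play no role rationally. For $n\geq2$ we thus have a homomorphism
\[
\IK_n\colon\pi_n\BDiff_\partial(D^4)\otimes\R\longrightarrow\cH_n .
\]

\begin{thm}\label{T:main}
The map $\IK_n$ is surjective for every $n\geq5$.
\end{thm}

The only graph homology in degrees $n\leq4$ is the class of the tetrahedron in degree $2$ (see the tables in \cite{KWZ}), and that class is realized in \cite{Wat}. Together with Theorem~\ref{T:main}, this accounts for all of graph homology. Our proof does not use the results of \cite{Wat}.

We will need the following theorem, which we have translated into the present grading.

\begin{thm}[Willwacher {\cite[Theorem 1.1]{Wil}}]\label{T:Wil}
In loop order $\ell$, graph homology vanishes in degrees greater than $2\ell-4$. In degree $2\ell-4$ it is isomorphic to the weight $\ell$ part of the Grothendieck--Teichm\"uller Lie algebra $\mathfrak{grt}_1$.
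\end{thm}

By work of Brown \cite{Bro}, $\mathfrak{grt}_1$ contains a free Lie algebra $\mathfrak f$ with one generator in each odd weight $\geq3$. This gives

\begin{cor}\label{C:grt}
For $\ell\geq5$, the rank of $\pi_{2\ell-5}\Diff(S^4)$ is at least the dimension of $\mathfrak f$ in weight $\ell$. In particular $\pi_i\Diff(S^4)\otimes\Q\neq0$ for $i=5$ and for all odd $i\geq9$, and the rank grows at least exponentially along the odd integers.
\end{cor}

Graph homology is much larger than $\mathfrak{grt}_1$. Its part of loop order $\ell$ is the top weight cohomology of the moduli space of curves of genus $\ell$ \cite{CGP}, and Borinsky \cite{Bor} has shown that the Euler characteristic of this part grows faster than any exponential. By Theorem~\ref{T:main}, the same is then true of the total rank of the groups $\pi_i\Diff(S^4)$ with $i\leq n$, as a function of $n$.

The closest earlier results are Watanabe's theorem and the recent work of Botvinnik and Watanabe \cite{BW2}, who extend clasper surgery to graphs of higher valence for disks of sufficiently large even dimension. In high dimensions one can also study diffeomorphisms of disks by applying embedding calculus to connected sums of products of spheres \cite{KRW,KK}, and our strategy is modeled on this. In dimension four the relevant spheres have codimension two, so the convergence theorem of Goodwillie and Klein \cite{GK} does not apply to them. To our knowledge, no class outside the trivalent degree was known to be non-zero on $D^4$-bundles.

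We now describe the proof. Let $N$ be the connected sum of $\R^4$ with $g$ copies of $S^2\times S^2$, and let $S_i$ be the first factor of the $i$th summand. Surgery on the spheres $S_i$ gives back $\R^4$. A family of embeddings of these spheres therefore gives a disk bundle (compare \cite{BW1}), and we look for a family whose disk bundle has a prescribed invariant $x\in\cH_n$.

The first step is algebraic. To a region of $N$ we attach a complex of graphs with hairs labeled by forms on the region. It receives the invariants of bundles that are trivial outside the region. Part of its differential cuts an edge and labels the two new hairs by dual cohomology classes. The class $x$ lives in the complex of the complement of the spheres, and it dies in the complex of $N$ when $g$ is large. This vanishing phenomenon was discovered by Felder, Naef, and Willwacher \cite{FNW}.

The second step turns a null-homotopy of $x$ into a \emph{formal} family of spheres, that is, into compatible families of embeddings of small pieces of the spheres. This uses a model for configuration spaces of $N$ of the kind built in \cite{LV} for Euclidean space and in \cite{CW} for closed manifolds.

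The third step replaces the convergence theorem, and it is the main new idea. Each $S_i$ has many parallel dual spheres. After removing at least one of them, a meridian of $S_i$ bounds a disk in the boundary. The light bulb trick \cite{Gab,KT} then promotes formal families to actual ones. Our formal family cannot be expected to avoid any given dual sphere. However, a configuration of finitely many points avoids most of them. The formal family is therefore covered by pieces on which the light bulb trick is available, and we show that the resulting actual families can be assembled, rationally, into one.

\subsection{Plan of the paper}

\begin{itemize}
\item In Section~\ref{sec:notation} we fix conventions and describe $N$ and the submanifolds of it that we use.
\item In Section~\ref{sec:diagrams} we define labeled diagrams and their integrals.
\item In Section~\ref{sec:local} we build the complex attached to a region and show that it determines Kontsevich's classes.
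\item In Sections~\ref{sec:vanishing}, \ref{sec:balls}, and \ref{sec:realization} we carry out the three steps above. Section~\ref{sec:realization} depends only on Section~\ref{sec:notation}.
\item In Section~\ref{sec:proof} we put the steps together. An index of notation is given in the Appendix.
\end{itemize}

\section{Notation, cubes, and the manifold $N$}\label{sec:notation}

\subsection{Notation}\label{sec:conv}

Forms and chain complexes have real coefficients, and CDGAs are $\mathbb Z$-graded. Spaces are pointed. We write $\pi_q^\R=\pi_q\otimes\R$ for $q\geq2$, and $[k]=\{0,\dots,k\}$. The symbol $\holim_{I\subset[k]}$ denotes the homotopy limit over the \emph{non-empty} subsets of $[k]$, and $\tfib$ denotes the total homotopy fiber of a full cube.

We compare finite homotopy limits by the five lemma. If a map of diagrams over a finite poset of dimension $D$ is an isomorphism on $\pi^\R_q$ for $a\leq q\leq b$, where $a\geq2$, then the map of homotopy limits is one for $a+1\leq q\leq b-D-1$. The same holds for total fibers. It also holds for the linear extensions $\pi_q^\R Y\to\pi_qY'$ when the groups $\pi_qY'$ are naturally real vector spaces.

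For a simply connected space $Y$, let $LY$ be the chain complex underlying Quillen's Lie model \cite{Qui}, tensored with $\R$ and graded so that $H_q(LY)=\pi^\R_qY$. It is a functor of $Y$. For a finite diagram of simply connected spaces, $H_q(\holim LY)=\pi_q^\R\holim Y$ for $q\geq2$.

\subsection{The manifold $N$ and its fixed sets}\label{sec:N}

Fix $m\geq1$, put $g=3m$, and divide $\{1,\dots,g\}$ into three \emph{groups} of $m$ indices. Let $N=\R^4\,\#\,g(S^2\times S^2)$, and let $N_0\subset N$ be a compact part whose complement is the outside of a ball in $\R^4$.

In the $i$th summand, the sphere $S_i=S^2\times\{*\}$ has a tubular neighborhood $S^2\times D^2$. Choose a square $Q=[0,1]^2\subset S^2$ and set $H_i=Q\times D^2$. Join the $g$ balls $\overline{(S^2\setminus Q)}\times D^2$ by $g-1$ thickened arcs to form a ball $A_0$, and set
\[
A=A_0\cup H_1\cup\dots\cup H_g\subset\inte N_0 .
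\]
For $t$ in a small disk of $S^2\setminus Q$, let $C_{i,t}=\{t\}\times S^2$ be the dual sphere in the $i$th summand, and let $C_t=\bigsqcup_iC_{i,t}$. We may assume that these spheres avoid the arcs and the disks used to form the connected sum. For a finite set $T$ of such points we write $C_T=\bigcup_{t\in T}C_t$.

Surgery on the $S_i$ identifies a neighborhood of $\overline{N\setminus A}$ with a neighborhood of $\overline{\R^4\setminus A'}$, where $A'$ is a compact $1$-handlebody. The identification is the identity near infinity. Since $N$ is spin and $N\setminus A$ is simply connected, the standard framing of $\R^4$ extends from this neighborhood to a framing $\tau$ of the complement in $N$ of a point inside $A_0$.

Choose finitely many disjoint closed intervals $\iota_0,\iota_1,\dots$ in $(0,1)$. The $s$th \emph{vertical wall} is the union over $i$ of the subsets $\iota_s\times[0,1]\times D^2\subset H_i$. \emph{Horizontal walls} are defined in the same way using $[0,1]\times\iota_s$. For $S\subset\{1,2,3\}$ and sets $I,J$ of indices of walls, let
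\[
A^S(I,J)
\]
be the closure of the set obtained as follows. Take the union of $A_0$ with the handles $H_i$ of the groups in $S$, and remove the vertical walls in $I$ and the horizontal walls in $J$. We omit $S$ when $S=\{1,2,3\}$, and we omit $J$, or both $I$ and $J$, when they are empty. These finitely many submanifolds with corners are called the \emph{fixed sets}.

If $I\neq\emptyset$, then $A^S(I)$ is a ball with $1$-handles attached. If $I$ and $J$ are both non-empty, then $A^S(I,J)$ is the disjoint union of a ball containing $A_0$ and of balls that we call \emph{cells}. In each handle the cells form $|I|-1$ columns and $|J|-1$ rows.

For a fixed set $U$ we put
\[
B(U;T)=\BDiff_c\bigl(\inte N_0\setminus(U\cup C_T)\bigr),\qquad B(U)=B(U;\emptyset),
\]
where $\Diff_c$ denotes compactly supported diffeomorphisms. These spaces are contravariant in $U$ and in $T$. Surgery gives a map $B(A)\to\BDiff_c(\R^4)\simeq\BDiff_\partial(D^4)$.

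\subsection{Multiple disjunction}

By isotopy extension, the homotopy fiber of $B(U;T)\to B(A_0;T)$ is a union of components of the space of embeddings of $U$ in $\inte N_0\setminus C_T$ relative to $A_0$. (The part of $C_T$ inside $A_0$ is ignored here.)

We use the theorem of Goodwillie and Klein \cite{GK} only for handles of index at most one, in the following form. Suppose that $k+1\geq2$ disjoint collections of handles of index at most one are attached to a codimension zero submanifold of a $4$-manifold. Then the $(k+1)$-cube of embedding spaces obtained by omitting some of the collections is $k$-cartesian. Applied to the horizontal walls, this shows that for $I\neq\emptyset$ the map
\begin{equation}\label{eq:GK}
\tfib_S B(A^S(I);T)\longrightarrow\holim_{J\subset[k]}\tfib_SB(A^S(I,J);T)
\end{equation}
is an isomorphism on $\pi_q$ for $1\leq q\leq k-4$.

\section{Labeled diagrams and their integrals}\label{sec:diagrams}

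In this section $M$ is either $N$ or $\R^4$, and $M_0$ is $N_0$ or the ball obtained from it by surgery. When $M=\R^4$, the framing $\tau$ is the standard one and the only fixed set is $A'$.

\subsection{Labels, families, and propagators}

Let $\vol$ be the invariant volume form of total mass $1$ on $S^3$. Let $\upsilon$ be a $3$-form on $M$, supported outside $M_0$, which near infinity is the pullback of $\vol$ under $x\mapsto x/|x|$. The complex of \emph{labels} is
\[
\cO=\Omega_c(M)\oplus\R\upsilon .
\]
Since $d\upsilon$ generates $H_c^4(M)$, we have $H(\cO)=H^2_c(M)$. For $M=N$, a basis is given by closed forms $s_i$ and $s_i^*$ Poincar\'e dual to $S_i$ and $C_{i,t}$. Tensor products are algebraic, and we regard elements of $\cO\otimes\cO$ as forms on $M\times M$.

Let $\sigma$ be the global angular $3$-form on the tangent sphere bundle of $M$, for a connection which is the trivial connection of $\tau$ outside a small ball inside $A_0$. Thus $\sigma$ is invariant under the antipodal map and has fiber integral $1$, and $d\sigma$ is pulled back from $M$.

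A \emph{family relative to} a fixed set $U$ is a smooth bundle $E\to X$ with fiber $M$, trivialized near $U\cup\overline{(M\setminus M_0)}$, together with a framing of the vertical tangent bundle over the remaining part which agrees with $\tau$ near that set. The form $\sigma$ extends to the vertical sphere bundle of $E$ as the pullback of $\vol$ under the framing. A \emph{label map} is a chain map $F\colon\cO\to\Omega(E)$ such that $F(\varphi)=\varphi$ near infinity for each $\varphi$.

We use the usual fiberwise Fulton--MacPherson compactifications of configuration spaces, including the faces where points go to infinity \cite{Kon,Wat}. The space $C_2(E)$ for two points has a \emph{diagonal face}, which is the vertical sphere bundle, and \emph{faces at infinity}.

Fix a compactly supported function $f$ on $M$ that equals $1$ near $M_0$. Fix also a map $c\colon M\to\R^4$ that is the identity near infinity and vanishes near the support of $f$. The pullback of $\vol$ under the direction from $c(x)$ to $c(y)$ is a closed form $G$, defined near the faces at infinity of $C_2(E)$.

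\begin{defin}
A \emph{propagator} is a $3$-form on $C_2(E)$ which is invariant under the exchange of the two points, equals $G$ near the faces at infinity, and restricts on the diagonal face to the sum of $\sigma$ and a form pulled back from $E$.
\end{defin}

\subsection{The CDGAs of diagrams}

A \emph{diagram} is a finite graph without loops, with \emph{external} vertices $0,\dots,j$ and further \emph{internal} vertices, together with \emph{hairs}. A hair is a half-edge attached to a vertex and labeled by an element of $\cO$. Internal vertices have valence at least $3$, counting hairs. Diagrams are linear in their labels. Edges are unoriented and have degree $3$, and edges and hairs are permuted with Koszul signs. In particular, diagrams with multiple edges vanish.

A diagram with $e$ edges and $v$ internal vertices has degree $3e-4v$ plus the sum of the degrees of its labels. Its \emph{weight} is
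\[
w=\sum_{\text{internal vertices}}(\text{valence}-2)\ \geq\ v .
\]

Diagrams are multiplied by taking the disjoint union and identifying the external vertices. The resulting algebra is free graded commutative on two kinds of generators. A \emph{strut} is an edge between external vertices or a hair at an external vertex. A \emph{connected diagram} is one whose internal vertices span a connected graph and meet every edge and hair. If that graph has first Betti number $b$, and $h$ is the number of hairs plus the number of edges to external vertices, then $w=2b-2+h$. When all labels have degree at least $2$, the inequality $v\leq w$ gives
\begin{equation}\label{eq:degree}
\text{degree}\ \geq\ b-1+h\ \geq\ w/2,\qquad\text{and}\qquad\text{degree}\ \geq\ w+1\ \text{ if }b=0 .
\end{equation}

Let $K\in\cO\otimes\cO$ be closed, symmetric, and of degree $4$. We define a differential on diagrams as the signed sum of three operations: differentiating a label, contracting an edge that has an internal endpoint, and \emph{cutting} an edge, which means replacing it by two hairs labeled by $K$. We denote this CDGA by $\cD_K(j)$, and by $\cD_K$ when there are no external vertices.

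If $\lambda\in\cO\otimes\cO$ is symmetric of degree $3$, there is a morphism of CDGAs
\[
\psi_\lambda\colon\cD_{K+d\lambda}(j)\longrightarrow\cD_K(j).
\]
It replaces each edge by the sum of that edge and a pair of hairs labeled by $\lambda$.

\subsection{Integration}\label{sec:stokes}

\begin{lemma}\label{L:stokes}
Let $E\to X$ be a family with a label map $F$ and disjoint sections $x_0,\dots,x_j$. Let $P$ be a form on $C_2(E)$ such that $dP=(F\otimes F)K$ and such that $P+(F\otimes F)\lambda$ is a propagator for some symmetric $\lambda$. Put $P$ on the edges of a diagram, apply $F$ to the labels, place the external vertices on the sections, and integrate over the internal vertices. This defines a morphism of CDGAs $\cD_K(j)\to\Omega(X)$. The same is true without external vertices.
\end{lemma}

\begin{proof}
Multiplicativity is Fubini's theorem. In the fiberwise Stokes formula, the differential of the integrand gives the label and cutting terms. A face where exactly two vertices collide gives the contraction of the edge between them, or zero if there is no such edge. We show that the other faces contribute nothing, following \cite{Kon} and \cite[Section 9]{LV}.

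Suppose that $a\geq3$ vertices collide. On the edges among them, $P$ is $\sigma$ plus a form pulled back from $E$. After expanding, we must integrate a product of copies of $\sigma$ over configurations of $a$ points in a tangent space, modulo translations and dilations. If some vertex meets at most one $\sigma$-edge, the product is pulled back from a space of smaller fiber dimension. If some vertex meets exactly two, reflect it in the midpoint of its two neighbors. This preserves the orientation and exchanges two odd forms, so the integral vanishes. Otherwise the product has degree at least $9a/2$. Since $\sigma$ is locally pulled back from a sphere bundle over a manifold of dimension at most four, the product is locally pulled back from a space of dimension at most $4a-1$. So it is zero.

Suppose that $a\geq1$ vertices go to infinity. Writing $P$ as a propagator minus $(F\otimes F)\lambda$, we reduce to the case where all edges carry a propagator. On this face, each edge or hair at one of the $a$ vertices carries a $3$-form pulled back from the configurations of $a$ points in $\R^4\setminus0$ modulo dilations, or carries zero. There are at least $3a/2$ such edges and hairs, and $9a/2>4a-1$.
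\end{proof}

For $M=\R^4$ and a closed propagator, the lemma with $K=0$ gives a chain map $\cG\to\Omega(X)$. The induced map on cohomology defines Kontsevich's classes, and hence $\IK_n$. It does not depend on the closed propagator. Indeed, the difference of two of them is a closed $3$-form in a complex that computes the cohomology of $E\times_XE$ with fiberwise compact supports, and this cohomology vanishes below degree $8$. So the two propagators are joined by a closed propagator over $[0,1]\times X$.

\section{The complex attached to a fixed set}\label{sec:local}

In this section we attach to each fixed set $U$ a chain complex $\g(U)$ that receives the invariants of families relative to $U$. To make it a strict functor of $U$, we split the propagator into a short-range part and a smooth part, as in \cite{Cos}.

We fix a bound $w_0$ on weights, a complete metric on $N$ that is standard outside $N_0$, and a closed set $\cC$ consisting of $N\setminus A$ and a thin collar of $\partial A$ in $A$. We regard $\cC$ also as a subset of $\R^4$, and give $\R^4$ a metric that agrees with that of $N$ near $\cC$. Set
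\[
U_\rho=\{x:\dist(x,M\setminus U)>\rho\},
\]
and let $\cO(U_\rho)$ be the complex of forms with compact support in $U_\rho$. We take $\eps>0$ so small that $3w_0\eps$ is less than the width of the collar and is small compared with the walls, the cells, and the gaps between them. In particular, $U_\rho$ is isotopic to $\inte U$ for $\rho\leq3w_0\eps$.

\subsection{Short-range parametrices}

\begin{lemma}\label{L:param}
There are a symmetric $3$-form $P$ on $C_2(N)$ and symmetric tensors $K,\lambda\in\cO\otimes\cO$ with the following properties.
\begin{enumerate}
\item We have $dP=K$, and $P+\lambda$ is a propagator whose differential is
\[
\Delta=\pm\sum_i(s_i\otimes s_i^*+s_i^*\otimes s_i).
\]
\item If $(x,y)$ is in the support of $P$ and $x\in N_0$, then $\dist(x,y)<\eps/2$.
\end{enumerate}
There are data $P',K',\lambda'$ on $\R^4$ with the same properties, for which $P'+\lambda'$ is closed and $P'=P$ near $\cC\times\cC$.
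\end{lemma}

\begin{proof}
Say that a form on $M\times M$ has \emph{locally finite rank} if it is locally a finite sum of products $\alpha(x)\wedge\beta(y)$. These forms make up a subcomplex of the de Rham complex of sheaves, and the inclusion is a quasi-isomorphism on stalks. The subcomplex and the quotient are modules over the functions of locally finite rank, which admit partitions of unity near compact sets. So the compactly supported sections of the quotient over any open set form an acyclic complex. This proves:
\begin{itemize}
\item[$(*)$] If a closed form $\varphi$ has locally finite rank outside a compact subset of an open set $W$, then $\varphi-d\beta$ has locally finite rank everywhere, for some $\beta$ with compact support in $W$.
\end{itemize}

Let $W$ consist of the pairs $(x,y)$ such that $\dist(x,y)<\eps/2$ or $x,y\notin N_0$. Choose a symmetric form $P_1$ supported in $W$ as follows. Near the diagonal, it is the pullback of $\sigma$ under the midpoint and direction of $(x,y)$. Near the faces at infinity, it is $G-f\otimes\upsilon-\upsilon\otimes f$. Then $dP_1$ is smooth on $N\times N$, and $(*)$ applies to it. Symmetrize $\beta$ and put $P=P_1-\beta$ and $K=dP$.

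The closed form $K+d(f\otimes\upsilon+\upsilon\otimes f)$ has compact support and locally finite rank, so it lies in $\Omega_c\otimes\Omega_c$. By the K\"unneth formula it equals $\Delta-d\lambda_1$, where $\lambda_1\in\Omega_c\otimes\Omega_c$ is symmetric and $\Delta$ is a tensor in the $s_i$ and $s_i^*$. Put $\lambda=f\otimes\upsilon+\upsilon\otimes f+\lambda_1$. Then $P+\lambda$ is a propagator with differential $\Delta$. Stokes' formula, applied to its product with two closed compactly supported $2$-forms, shows that $\Delta$ is the inverse of the intersection form up to sign.

On $\R^4$, choose $P_1'$ equal to $P_1$ near $\cC\times\cC$. Subtract from it $\chi(x)\chi(y)\beta$, where $\chi$ is a cutoff function equal to $1$ near $\cC$. Then argue as before, applying $(*)$ in the complement of $\cC\times\cC$.
\end{proof}

\subsection{The algebra $\cA(U)$}

Let $\cA$ be the subalgebra of $\cD_K$ generated by the connected diagrams of weight at most $w_0$. The differential preserves total weight, so $\cA$ is a sub-CDGA. Integration over $N$ itself, using $P$, gives an augmentation $z_0\colon\cA\to\R$.

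\begin{defin}
The algebra $\cA(U)$ is the quotient of $\cA$ by the relations $\Gamma=z_0(\Gamma)$, one for each connected diagram $\Gamma$, of weight $w\leq w_0$ say, that has a label in $\cO(U_{w\eps})$.
\end{defin}

\begin{lemma}\label{L:ideal}
The differential of $\cA$ descends to $\cA(U)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ have weight $w$ and a label in $\cO(U_{w\eps})$. We show that $d\Gamma$ equals $z_0(d\Gamma)=0$ in $\cA(U)$. Every term of $d\Gamma$ is again connected of weight $w$ with such a label, except for those obtained by cutting a separating edge.

Such a term is a sum $\sum\Gamma_1(\alpha)\Gamma_2(\beta)$, where $K=\sum\alpha\otimes\beta$ and the weights satisfy $w_1+w_2=w$. Say that $\Gamma_1$ carries the given label. We may then replace $\Gamma_1(\alpha)$ by $z_0(\Gamma_1(\alpha))$. This leaves $\Gamma_2$ with the label $\sum z_0(\Gamma_1(\alpha))\beta$. Since $\Gamma_1$ has at most $w_1$ vertices, Lemma~\ref{L:param}(2) shows that this new label is supported within $w_1\eps$ of the support of the given one. It therefore lies in $\cO(U_{w_2\eps})$, and the term equals its image under $z_0$.
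\end{proof}

The algebra $\cA(U)$ is free on the elements $\Gamma-z_0(\Gamma)$, where the labels of a diagram of weight $w$ are taken in $\cO/\cO(U_{w\eps})$. Let $V(U)$ be the span of these generators, with the linear part of the differential, and let
\[
\g(U)=V(U)^\vee
\]
be the dual chain complex. If $U\subset U'$, then $\g(U')\subset\g(U)$. We write $\g^{\geq w}$ for the subcomplex of functionals that vanish in weights less than $w$, and we put $\g_{\leq w}=\g/\g^{\geq w+1}$.

On the associated graded of $V(U)$ for the weight filtration, the differential differentiates labels, contracts edges, and cuts non-separating edges. The generators with at least one hair span a subcomplex of $V(U)$, and the quotient is the part of $\cG$ of weight at most $w_0$. So a graph cycle of loop order $\ell$, with $2\ell-2\leq w_0$, is a cycle in $\g^{\geq2\ell-2}(U)$.

\begin{lemma}\label{L:poly}
If $k,k''\geq w+2$, the map
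\[
\g_{\leq w}(A)\longrightarrow\holim_{I\subset[k],\,J\subset[k'']}\g_{\leq w}(A(I,J))
\]
is a quasi-isomorphism.
\end{lemma}

\begin{proof}
We treat $I$, and the same argument then applies to $J$ for each $I$. The $\rho$-neighborhoods of the vertical walls are disjoint. So, as a cube of graded vector spaces, $I\mapsto\cO/\cO(A(I)_\rho)$ has the form $I\mapsto E_\emptyset\oplus\bigoplus_{s\in I}E_s$ with projections as maps. The total complex of the $h$th tensor power of such a $(k+1)$-cube is exact when $h\leq k$. A connected diagram of weight at most $w$ has at most $w+2$ hairs. Taking coinvariants under automorphisms of graphs and taking duals are both exact.
\end{proof}

\subsection{The invariants of families}

We regard a sheaf on the category of smooth manifolds as a space in the usual way. Its homotopy groups are concordance classes of sections over spheres \cite[Section 2.4]{MW}. Let $\cM(U)$ be the sheaf that sends $X$ to the set of CDGA maps $\cA(U)\to\Omega(X)$, with base point $z_0$.

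A chain map $\mu\colon V(U)\to\Omega(X)$ of degree $-1$ gives a loop $z_0+dt\wedge\mu$ in $\cM(U)$. This defines a natural map from the sheaf of such chain maps to $\Omega\cM(U)$, and it is a weak equivalence. To see this, note that the weight filtration makes $\cM(U)$ a tower of principal fibrations whose fibers are the sheaves of chain maps out of the graded pieces of $V(U)$, as in \cite{BG}. The map is an equivalence on each of these fibers. So for every finite diagram of fixed sets,
\begin{equation}\label{eq:MC}
\pi_q\holim\cM(U)\cong H_q(\holim\g(U))\qquad(q\geq2).
\end{equation}

\begin{defin}\label{D:deco}
A \emph{decoration} of a family $E\to X$ relative to $U$ consists of a label map $F$ and a form $P_E$ on $C_2(E)$ such that:
\begin{enumerate}
\item $F(\varphi)=\varphi$ on $X\times U$ for every $\varphi$, and $F(\varphi)$ is the extension of $\varphi$ by zero when $\varphi$ is supported in $\inte U$;
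\item $dP_E=(F\otimes F)K$, and $P_E+(F\otimes F)\lambda$ is a propagator;
\item $P_E(x,y)=P(x,y)$ when $x\in U_\eps$, where the right side means $0$ if $y\notin U$.
\end{enumerate}
Let $\cB(U)$ be the sheaf of decorated families, realized as subsets of $X\times\R^\infty$. Its base point is $N$ with the decoration $(\mathrm{id},P)$.
\end{defin}

If a connected diagram of weight $w$ has a label in $\cO(U_{w\eps})$, then its integrand is supported where all vertices lie in $U_\eps$. There all the data are standard. So Lemma~\ref{L:stokes} gives maps
\[
B(U)\longleftarrow\cB(U)\stackrel{z}{\longrightarrow}\cM(U),
\]
which are natural in $U$.

\begin{prop}\label{P:deco}
The homotopy groups $\pi_q$ of the homotopy fiber of $\cB(U)\to B(U)$ are torsion for $q\geq3$.
\end{prop}

\begin{proof}
The space of framings has this property, because the rational homotopy of $SO(4)$ is in degree $3$ and $N_0\setminus U$ has no $0$-cells relative to its boundary. It remains to show the following for $q\geq4$: if a family over $\R^q$ is decorated outside a ball, then the decoration extends over $\R^q$ after enlarging the ball. All forms below vanish outside a fixed larger ball $D\subset\R^q$.

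First extend $F$ as a linear map satisfying Definition~\ref{D:deco}(1) and the condition at infinity, using cutoff functions. Its failure to be a chain map is a chain map of degree $1$ from $\cO/\cO(\inte U)$ to the compactly supported forms on $E$ that vanish on $\R^q\times U$. The source has cohomology in degrees at most $3$. The target computes $H_c^*(\inte D\times(N\setminus U))$, which vanishes in degrees at most $q$. So this chain map is null-homotopic, and we can correct $F$.

Next use a partition of unity to extend $P_E$ so that it satisfies all the conditions except the equation for $dP_E$. The form $dP_E-(F\otimes F)K$ is closed and symmetric. It vanishes near the faces at infinity and when one point is in $U_\eps$, and its restriction to the diagonal face is pulled back from $E$. Collapsing the diagonal face gives back the fiberwise product. So forms with these properties compute the symmetric part of $H_c^*(\inte D\times(N\setminus\overline{U_\eps})^2)$, which vanishes in degrees at most $q+1$. Our form has degree $4$, so we can correct $P_E$.
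\end{proof}

\subsection{Recovering Kontsevich's classes}

\begin{prop}\label{P:recover}
Suppose that $w_0\geq2n$. Let $\xi\in\pi_n^\R\cB(A)$, and let $\xi'\in\pi_n^\R\BDiff_\partial(D^4)$ be its image under surgery. If $z(\xi)$ and $x\in\cH_n$ have the same image in $H_n(\g_{\leq2n}(A))$, then $\IK_n(\xi')=x$.
\end{prop}

\begin{proof}
Define $\cA'(A')$ and $z_0'$ in the same way as $\cA(A)$ and $z_0$, using $\R^4$ and $P'$. For $w\leq w_0$ the label complexes $\cO/\cO(A_{w\eps})$ and $\cO/\cO(A'_{w\eps})$ coincide. So we can match each generator $\Gamma-z_0(\Gamma)$ with the generator $\Gamma-z_0'(\Gamma)$. This respects the differentials. Indeed, they involve only $K$ and integrals over connected configurations with a vertex near $N\setminus A_{w\eps}$. By Lemma~\ref{L:param}(2) such configurations lie in $\cC$, where the data on $N$ and on $\R^4$ agree.

A decorated family $E$ relative to $A$ gives a decorated family $E'$ with fiber $\R^4$ relative to $A'$, by keeping the data over $\cC$ and using the standard data on $A'$. The two families have the same integrals on matching generators. The reason is that configurations contained in $A_\eps$, or in $A'_\eps$, cancel against $z_0$, or $z_0'$, and all other configurations in the support lie over $\cC$.

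The form $P_{E'}+(F\otimes F)\lambda'$ is a closed propagator on $E'$. So the Kontsevich class of a cocycle $\gamma\in\cG$ of degree $n$ is the integral of the cocycle $\psi_{\lambda'}(\gamma)\in\cA'(A')$. By \eqref{eq:degree}, this cocycle involves only weights at most $2n$. On an element of $\pi_n\cM(A)$, represented in the form $z_0+dt\wedge\mu$, its value depends only on its linear part. That linear part is $\gamma$ plus diagrams with hairs. Therefore $\IK_n(\xi')(\gamma)=x(\gamma)$.
\end{proof}

\section{Graph homology dies in $N$}\label{sec:vanishing}

The aim of this section is to prove the following proposition, which is a variant of the vanishing theorem of \cite{FNW}.

\begin{prop}\label{P:vanish}
If $m\geq4w+4$ and $S\neq\{1,2,3\}$, then $H_q(\g^{\geq w}(A^S))=0$ for $q\leq w$.
\end{prop}

We begin with a combinatorial lemma.

\begin{lemma}\label{L:matroid}
Consider a finite matroid of rank $b$ and a set of $c\geq2b$ colors. Form the augmented chain complex of the simplicial complex whose simplices are the independent sets with an injective coloring. Its homology is concentrated on the sets of cardinality $b$.
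\end{lemma}

\begin{proof}
We use induction on the number of elements. Suppose that some element is neither a loop nor a coloop. The colored sets not containing it form the complex of the deletion, which has rank $b$. The quotient is a sum of shifted copies of the complex of the contraction, which has rank $b-1$, with $c-1$ colors. Both have homology only in cardinality $b$. If there is no such element, we have the $b\times c$ chessboard complex. It is $(b-2)$-connected for $c\geq2b-1$ by \cite[Theorem 1.1]{BLVZ}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:vanish}]
It is enough to show that each graded piece of weight $w'\geq w$ has no homology in degrees at most $w$. Call an index $i$ \emph{free} if its group is not in $S$. There are at least $m$ free indices.

The long exact sequence of $\cO(A^S_\rho)\subset\cO$ shows that $H(\cO/\cO(A^S_\rho))$ has a basis consisting of all the $s_i^*$, the $s_i$ with $i$ free, and one class of degree $3$. The class of $K$ is that of $\Delta$.

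Filter the graded piece by the number of vertices and then by the number of edges. Its homology is then bounded above by the homology of the following complex $\mathcal E$. It is spanned by the connected diagrams of weight $w'$ whose labels are basis elements. Its differential, which is the dual of cutting, glues a hair $s_i$ to a hair $s_i^*$ at a different vertex, for $i$ free.

All labels have degree at least $2$, so by \eqref{eq:degree} there is nothing to prove when $w'>2w$. Assume that $w'\leq2w$. We show that the homology of $\mathcal E$ is a subquotient of the span of the trees. This suffices, since trees have degree at least $w'+1$.

Call an index \emph{simple} for a diagram if it is free and occurs on exactly two hairs, once as $s_i$ and once as $s_i^*$. Filter $\mathcal E$ by the number of hairs that do not belong to simple indices. On the associated graded, only simple pairs are glued. The associated graded therefore splits according to the graph $\widehat\Gamma$, possibly with loops and multiple edges, that is obtained by gluing all the simple pairs.

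The summand of $\widehat\Gamma$ consists of the coinvariants under $\operatorname{Aut}\widehat\Gamma$ of a complex with the following basis. Choose a set of edges of $\widehat\Gamma$ that contains all the loops and whose removal leaves $\widehat\Gamma$ connected. Orient these edges, and color them injectively by free indices that do not occur on the hairs of $\widehat\Gamma$. The differential removes one edge other than a loop from the set.

Once the choices on the loops are fixed, this is the complex of Lemma~\ref{L:matroid} for the cographic matroid of the remaining graph, with each element doubled. There are enough colors, because $\widehat\Gamma$ has at most $w'+2$ hairs, its first Betti number is at most $w'/2+1$, and $m\geq2w'+4$. So the homology is concentrated on the maximal sets of edges, whose complements are trees.
\end{proof}

\begin{cor}\label{C:lift}
Suppose that $m\geq8n+4$ and $w_0\geq2n$. Then every $x\in\cH_n$ lies in the image of
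\[
H_n\bigl(\tfib_S\g(A^S)\bigr)\longrightarrow H_n(\g(A)).
\]
\end{cor}

\begin{proof}
We may assume that $x$ is non-zero and of a single loop order $\ell$. Put $w=2\ell-2\leq2n$. By Theorem~\ref{T:Wil}, $n+2\leq w$. The poset of proper subsets $S$ has dimension $2$. So by Proposition~\ref{P:vanish}, the homotopy limit of $\g^{\geq w}(A^S)$ over this poset has no homology in degree $n$. Hence $x\in H_n(\g^{\geq w}(A))$ lifts to the total fiber.
\end{proof}

\section{Complements of balls}\label{sec:balls}

In this section we show that $z$ is a real homotopy equivalence, in a relative sense and in a range, when the fixed set is a union of balls.

\begin{prop}\label{P:balls}
Let $U=A^S(I,J)$ with $I$ and $J$ non-empty. For $4\leq q\leq w_0/2-2$, the map $z$ induces an isomorphism
\[
\pi_q^\R\hofib\bigl(\cB(U)\to\cB(A_0)\bigr)\longrightarrow\pi_q\hofib\bigl(\cM(U)\to\cM(A_0)\bigr).
\]
\end{prop}

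Suppose that $U$ has $j$ cells. Choose a point $x_0$ in the middle of $A_0$ and points $x_1,\dots,x_j$ in the middles of the cells. Let $\cW(j)\subset\cD_\Delta(j)$ be the sub-CDGA of diagrams whose labels are among the $s_i$ and $s_i^*$. By \eqref{eq:degree} it has finite type. Since multiple edges vanish, its generators have degree at least $2$. So it is a simply connected Sullivan algebra. We compare both sides of Proposition~\ref{P:balls} with it.

\subsection{A model for configuration spaces}

The next lemma is the analog for $N$ of results in \cite{LV} and \cite{CW}, and its proof uses the blowing up argument of \cite[Section 8]{LV}.

\begin{lemma}\label{L:model}
Integration with the propagator $P+\lambda$ gives a quasi-isomorphism
\[
\cW(j)\otimes_{\cW(0)}\R\longrightarrow\Omega\bigl(\Conf_j(N\setminus\{x_0\})\bigr).
\]
\end{lemma}

\begin{proof}
We use induction on $j$ and the fibrations that forget the last point, whose bases are simply connected. It is enough to show that integration gives a quasi-isomorphism
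\[
\mathcal F=\cW(j)\otimes_{\cW(j-1)}\R\longrightarrow\Omega(N\setminus\{x_0,\dots,x_{j-1}\}).
\]
The algebra $\mathcal F$ is spanned by the products of generators that all meet the vertex $j$. Write $\mathcal F=\mathcal F_0\oplus\mathcal F_1\oplus\mathcal F_2$ as follows. The summand $\mathcal F_0$ is spanned by the unit and the single struts. In $\mathcal F_1$, the vertex $j$ has valence $1$ and is joined to an internal vertex. In $\mathcal F_2$, it has valence at least $2$.

The differential vanishes on $\mathcal F_0$. This summand maps isomorphically onto the cohomology of the target, which has a basis given by $1$, the $s_i$ and $s_i^*$, and the $j$ forms $(P+\lambda)(x_u,\cdot)$.

Filter $\mathcal F/\mathcal F_0$ by the number of edges, not counting the edge at $j$ in $\mathcal F_1$. The differential of the associated graded is the map $\mathcal F_1\to\mathcal F_2$ that contracts this edge. It is an isomorphism. Its inverse moves all the edges and hairs at $j$ to a new internal vertex joined to $j$. So $\mathcal F/\mathcal F_0$ is acyclic.
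\end{proof}

\subsection{Comparison with $\cA(U)$}

Let $\cW(j)_{\leq w_0}$ be the sub-CDGA generated by the struts and the connected diagrams of weight at most $w_0$.

\begin{lemma}\label{L:compare}
There is a commutative square of CDGA maps, formed by
\[
\phi\colon\cW(j)_{\leq w_0}\to\cA(U)\qquad\text{and}\qquad\phi\colon\cW(0)_{\leq w_0}\to\cA(A_0),
\]
with the following properties.
\begin{enumerate}
\item For a decorated family, $z\circ\phi$ is integration with the propagator $P_E+(F\otimes F)\lambda$ and the sections $x_u$.
\item Each map $\phi$ vanishes on struts. It induces a quasi-isomorphism from the indecomposables modulo struts to $V(U)$ or $V(A_0)$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
To define $\phi$, first apply $\psi_\lambda\colon\cD_\Delta(j)\to\cD_K(j)$. Then replace each generator that meets an external vertex by the number obtained by integrating it over $N$ with $P$, and leave the other generators unchanged.

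In a generator that meets an external vertex, the integrand is supported where all vertices are close to the points $x_u$. The proof of Lemma~\ref{L:ideal} therefore applies, with the external vertex in place of the distinguished label, and shows that $\phi$ is a chain map. The same observation gives (1). Struts are sent to constants of positive degree, that is, to zero.

For (2), filter by weight. We regard an edge to the external vertex $u$ as a hair with a formal label $\eta_u$. In the source, contracting such an edge lowers the weight, and cutting it produces a strut. So on the associated graded the source consists of connected diagrams with labels $s_i,s_i^*,\eta_u$, and its differential contracts internal edges and cuts non-separating ones.

The terms of $\phi$ in which $P$ remains on an edge to an external vertex, or in which a separating edge is cut, have lower weight or are decomposable. Now filter further by the number of internal edges. What remains of $\phi$ is the map induced by the map of labels
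\[
s_i\mapsto s_i,\qquad s_i^*\mapsto s_i^*,\qquad\eta_u\mapsto\lambda(x_u,\cdot)
\]
to $\cO/\cO(U_\rho)$.

The $3$-form $\lambda(x_u,\cdot)$ equals $\upsilon$ near infinity. Its differential is $-K(x_u,\cdot)$, which is supported near $x_u$ and has integral $1$. Since $U_\rho$ is a disjoint union of $j+1$ open balls, the images of the labels form a basis of $H(\cO/\cO(U_\rho))$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:balls}]
By Proposition~\ref{P:deco} and isotopy extension, the source is $\pi_q^\R$ of the space of framed configurations of $j$ points in $N\setminus A_0$. This manifold is parallelizable and $q\geq4$, so the source is $\pi_q^\R\Conf_j(N\setminus\{x_0\})$.

Struts have degree at most $3$, and generators of weight greater than $w_0$ have degree greater than $w_0/2$. So by \eqref{eq:MC} and Lemma~\ref{L:compare}(2), $\phi$ identifies the target with the dual of the $q$th cohomology of the indecomposables of $\cW(j)\otimes_{\cW(0)}\R$. By Lemma~\ref{L:model} and Sullivan's theory \cite{BG}, integration with $P+\lambda$ identifies the two groups. We must check that this isomorphism is the map induced by $z$.

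An element of the source is represented by a family over $D^{q+1}$, decorated relative to $A_0$, whose restriction to $S^q$ is decorated relative to $U$. Trivialize the family over the disk, relative to $A_0$. The points $x_1,\dots,x_j$ then give a map $S^q\to\Conf_j(N\setminus\{x_0\})$. By Lemma~\ref{L:compare}(1), the image of our element under $z$ is computed by integrating the diagrams of $\cW(j)$ along this map, using the framing, label map, and propagator of the family.

Pull back the framing, the label map, and the propagator along a contraction of the disk to its base point, and keep the map from $S^q$ fixed. By Lemma~\ref{L:stokes}, the integrals vary through a homotopy of CDGA maps. At the end they are the integrals of Lemma~\ref{L:model}.
\end{proof}

\section{Realization of formal families of spheres}\label{sec:realization}

This section is purely topological. Its goal is the following substitute for the convergence of embedding calculus.

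\begin{prop}\label{P:realize}
Let $n\geq2$ and $k\geq0$, and put $k'=k+n+2$. Every element in the image of
\[
\pi_n^\R\holim_{I\subset[k']}\tfib_SB(A^S(I))\longrightarrow\pi_n^\R\holim_{I\subset[k]}B(A(I))
\]
is the image of an element of $\pi_n^\R B(A)$.
\end{prop}

Fix a set $T_0$ of $r=n+2$ points $t$ as in Section~\ref{sec:N}. We write $\hocolim_T$ for the homotopy colimit over the non-empty subsets $T\subset T_0$, ordered by reverse inclusion.

\subsection{The light bulb trick}

Let $\Phi(T,I)$ be the result of applying $L$ to the universal cover of $B(A(I);T)$. Let $\Theta_k(T)$ be the cofiber of
\[
\Phi(T,\emptyset)\longrightarrow\holim_{I\subset[k]}\Phi(T,I).
\]

\begin{lemma}\label{L:bulb}
If $T\neq\emptyset$, the map $\Theta_{k+1}(T)\to\Theta_k(T)$ is zero on homology.
\end{lemma}

\begin{proof}
Put $s=k+1$. Let $Z(I)$ be the compact manifold obtained from $N_0$ by removing the interior of $A(I)$ and a thin tubular neighborhood of $C_T$. For $I\subset[k]$, possibly empty, $Z(I\cup\{s\})$ is obtained from $Z(I)$ by attaching one $2$-handle for each $i$. This $2$-handle is the part of the wall $s$ that lies in $H_i$.

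We construct a sphere in $\partial Z(I\cup\{s\})$ that meets the belt circle of this $2$-handle once. Let $p\in\partial Q$ be the midpoint of one end of the wall. Choose an arc in $S^2\setminus Q$ from $p$ to a point $t\in T$. We take it to avoid the other points of $T$ and the projections of the arcs that were used to form $A_0$. The sphere is the union of three pieces:
\begin{itemize}
\item the disk $\{p\}\times D^2$, which is parallel to the core of the $2$-handle;
\item the product of the arc with $\partial D^2$;
\item a parallel copy of the disk $C_{i,t}\setminus\inte A_0$, lying on the boundary of the neighborhood of $C_{i,t}$.
\end{itemize}
These $g$ spheres are disjoint. They do not meet the other walls, so they do not depend on $I$.

Attach $3$-handles along the spheres to obtain $Z^+(I)$. They cancel the $2$-handles, so the inclusion $Z(I)\subset Z^+(I)$ induces an equivalence on $\BDiff_\partial$. It is natural in $I\subset[k]$. Therefore the map
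\[
\tfib_{I\subset[k]}\Phi(T,I)\longrightarrow\tfib_{I\subset[k]}\Phi(T,I\cup\{s\})
\]
is split injective on homology. Its source is $\Theta_k(T)$ and its fiber is $\Theta_{k+1}(T)$, both shifted by one degree. The lemma follows.
\end{proof}

The splitting depends on the choice of $t$, so it is not natural in $T$. Nevertheless we have

\begin{cor}\label{C:bulb}
The map $\hocolim_T\Theta_{k+r}(T)\to\hocolim_T\Theta_k(T)$ is zero on homology.
\end{cor}

\begin{proof}
The homotopy colimit has a natural filtration with $r$ layers, each of which is a sum of shifts of values of the functor. A natural map that is zero on the homology of every value lowers the induced filtration of homology. So a composite of $r$ such maps is zero.
\end{proof}

\subsection{Covering formal families}

For $I\neq\emptyset$, let $Y(T,I)$ be the base point component of $\tfib_SB(A^S(I);T)$.

\begin{lemma}\label{L:cover}
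The spaces $Y(T,I)$ are simply connected. For every $k'$, the map
\[
\hocolim_T\holim_{I\subset[k']}LY(T,I)\longrightarrow\holim_{I\subset[k']}LY(\emptyset,I)
\]
is surjective on $H_n$.
\end{lemma}

\begin{proof}
For $I,J\neq\emptyset$, let $Y(T,I,J)$ be the base point component of $\tfib_SB(A^S(I,J);T)$. We may compute it from the corresponding spaces of embeddings of cells. The proof has three steps.

\emph{Step 1: Connectivity.}
For a set $\Lambda$ of at least two cells, let $R_\Lambda(T)$ be the total fiber of the cube formed by the spaces of embeddings of the subsets of $\Lambda$. By the Fadell--Neuwirth fibrations, it is the total fiber of the cube obtained by deleting subsets of $|\Lambda|-1$ given points from $\inte N_0\setminus(A_0\cup C_T)$.

Now let $T$ vary over the subsets of $T_0$ as well. The deleted sets are pairwise disjoint and closed, so the combined cube is strongly cocartesian. Its maps are $3$-connected in the directions of the points and $1$-connected in the directions of the $C_t$. We apply the higher Blakers--Massey theorem \cite[Theorem 2.3]{Goo}. It shows that $R_\Lambda(T)$ is $(2|\Lambda|-2)$-connected, and that so is the total fiber of $T\mapsto R_\Lambda(T)$ over any face of the cube of subsets of $T_0$.

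The maps that forget cells have sections, obtained by adding cells in a collar of $\partial N_0$. These sections are natural in $T$ and commute up to homotopy. So
\begin{equation}\label{eq:split}
\pi_*Y(T,I,J)=\bigoplus_\Lambda\pi_*R_\Lambda(T),
\end{equation}
where $\Lambda$ runs over the sets of cells of $A(I,J)$ that meet all three groups. In particular $Y(T,I,J)$ is $4$-connected. The complex
\[
\Psi(I,J)=\tfib_{T\subset T_0}LY(T,I,J)
\]
has a corresponding decomposition of its homology, in which the summand of $\Lambda$ lies in degrees at least $2|\Lambda|-1$.

\emph{Step 2: The homotopy limit over the walls.}
As functors of $(I,J)$, the groups \eqref{eq:split} and $H_*\Psi(I,J)$ come from bicosimplicial groups, as in \cite{Sin}. Bidegree $(p,q)$ corresponds to $p$ columns and $q$ rows of cells. The cofaces double a column or row or add one at the boundary, and the codegeneracies forget one.

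The poset of non-empty subsets of $[k]$ is cofinal in the $k$-truncated simplex category \cite[Section 6]{Sin}. So the spectral sequences of the homotopy limits over $I$ and $J$ are computed from the normalized cochains. Only the sets $\Lambda$ that meet every column and every row contribute to these, and such sets satisfy $|\Lambda|\geq\max(p,q)$. We draw two conclusions, both independent of the number of walls.
\begin{itemize}
\item[(a)] The homology of $\holim_{I,J}\Psi(I,J)$ lies in degrees at least $-1$, because
\[
2\max(p,q)-1-p-q\geq-1 .
\]
\item[(b)] For fixed $T$ and $I$, the homotopy of $\holim_JY(T,I,J)$ and the homology of $\holim_JLY(T,I,J)$ lie in degrees at least $2$, because
\[
2\max(q,3)-1-q\geq2 .
\]
\end{itemize}

\emph{Step 3: Conclusion.}
Take $J\subset[k'']$ with $k''$ large. By (b) and \eqref{eq:GK}, $Y(T,I)$ is simply connected, and $LY(T,I)\to\holim_JLY(T,I,J)$ is an isomorphism on homology in all degrees up to $k''-4$. So it is enough to prove the lemma with $\holim_JLY(T,I,J)$ in place of $LY(T,I)$.

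Finite homotopy limits and colimits of chain complexes commute. The cofiber of the map in question is therefore the $r$-fold suspension of $\holim_{I,J}\Psi(I,J)$. By (a), its homology lies in degrees at least $r-1>n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:realize}]
Start with an element of the source, which is $H_n(\holim_{I\subset[k']}LY(\emptyset,I))$. By Lemma~\ref{L:cover}, it lifts to $\hocolim_T\holim_{I\subset[k']}LY(T,I)$. Since $Y(T,I)$ is simply connected, it maps naturally to the universal cover of $B(A(I);T)$. We thus obtain a homology class of
\[
\hocolim_T\holim_{I\subset[k']}\Phi(T,I).
\]
Restrict this class to $I\subset[k]$. Since $k'=k+r$, Corollary~\ref{C:bulb} shows that the restricted class has image zero in $\hocolim_T\Theta_k(T)$. So it comes from $\hocolim_T\Phi(T,\emptyset)$. This complex maps to $\Phi(\emptyset,\emptyset)$, whose $n$th homology is $\pi_n^\R B(A)$. The resulting element has the required image, by naturality.
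\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix $n\geq5$ and $x\in\cH_n$. Choose, in this order,
\[
m=8n+4,\quad k=2n+2,\quad k'=k+n+2,\quad k''=n+k'+10,\quad w_0=2(n+k'+k''+10).
\]
Take vertical walls indexed by $[k']$ and horizontal walls indexed by $[k'']$, and then choose $\eps$ as in Section~\ref{sec:local}. The auxiliary horizontal walls in the proof of Lemma~\ref{L:cover} are unrelated to these choices.

By Corollary~\ref{C:lift}, $x$ lifts to $H_n(\tfib_S\g(A^S))$. Let
\[
y\in H_n\Bigl(\holim_{I\subset[k'],\,J\subset[k'']}\tfib_S\g(A^S(I,J))\Bigr)
\]
be the image of such a lift. A total fiber over $S$ does not change if each vertex is replaced by its fiber over the value at $A_0$. So Proposition~\ref{P:balls}, formula \eqref{eq:MC}, and the five lemma show that $y=z(\tilde y)$ for some
\[
\tilde y\in\pi_n^\R\holim_{I\subset[k'],\,J\subset[k'']}\tfib_S\cB(A^S(I,J)).
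\]
This is where we use that $n\geq5$.

By Proposition~\ref{P:deco}, we may exchange $\cB$ and $B$ in degree $n$ in every finite homotopy limit. By \eqref{eq:GK}, $\tilde y$ then comes from $\pi_n^\R\holim_{I\subset[k']}\tfib_SB(A^S(I))$. Proposition~\ref{P:realize} now gives an element
\[
\xi\in\pi_n^\R B(A)\cong\pi_n^\R\cB(A)
\]
that has the same image as $\tilde y$ in $\pi_n^\R\holim_{I\subset[k],\,J\subset[k'']}\cB(A(I,J))$.

Applying $z$, we see that $z(\xi)$ and $x$ have the same image in
\[
H_n\Bigl(\holim_{I\subset[k],\,J\subset[k'']}\g(A(I,J))\Bigr).
\]
By Lemma~\ref{L:poly}, they then agree in $H_n(\g_{\leq2n}(A))$. By Proposition~\ref{P:recover}, the class $\xi'$ obtained from $\xi$ by surgery satisfies $\IK_n(\xi')=x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:grt}]
Recall that $\Diff(S^4)\simeq O(5)\times\Diff_\partial(D^4)$. For $\ell\geq5$ we have $2\ell-4\geq6$. So by Theorems~\ref{T:main} and \ref{T:Wil}, the rank of $\pi_{2\ell-5}\Diff_\partial(D^4)$ is at least the dimension of $\mathfrak{grt}_1$ in weight $\ell$, and hence at least that of $\mathfrak f$.

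The Lie algebra $\mathfrak f$ is non-zero in every odd weight $\geq3$. It is non-zero in every even weight $\ell\geq8$, where it contains the bracket of the generators of weights $3$ and $\ell-3$. Its enveloping algebra has Poincar\'e series $(1-t^2)/(1-t^2-t^3)$. So its dimension in weight $\ell$ is asymptotic to $\beta^\ell/\ell$, where $\beta=1.324\ldots$ is the real root of $t^3=t+1$.
\end{proof}

\appendix
\section{Index of notation}

\begin{center}
\begin{tabular}{lll}
$\cG$, $\cH_n$, $\IK_n$ & graph complex, graph homology, Kontsevich's map & Section 1\\
$L$, $\pi_q^\R$ & Lie model, real homotopy groups & Section~\ref{sec:conv}\\
$A_0$, $A$, $A^S(I,J)$ & fixed sets in $N$ & Section~\ref{sec:N}\\
$C_T$ & union of dual spheres & Section~\ref{sec:N}\\
$B(U;T)$, $B(U)$ & classifying spaces of complements & Section~\ref{sec:N}\\
$\cO$, $\cD_K(j)$, $\psi_\lambda$ & labels, diagrams, change of propagator & Section~\ref{sec:diagrams}\\
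$P$, $K$, $\lambda$, $\Delta$ & parametrix and associated tensors & Lemma~\ref{L:param}\\
$\cA(U)$, $V(U)$, $\g(U)$ & algebra and complexes of a fixed set & Section~\ref{sec:local}\\
$\cB(U)$, $\cM(U)$, $z$ & decorated families and their invariants & Section~\ref{sec:local}\\
$\cW(j)$ & model for configuration spaces & Section~\ref{sec:balls}
\end{tabular}
\end{center}

\end{document}
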